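\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\CC}{\mathrm{CC}}
\newcommand{\CCl}{\mathrm{CC}^{\log}}
\newcommand{\Car}{\mathrm{Car}}
\newcommand{\ZCar}{\mathrm{ZCar}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Lag}{\mathrm{Lag}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\TX}{T^*\!X^{\log}}
\newcommand{\TY}{T^*Y^{\log}}
\newcommand{\calD}{\mathcal D}
\newcommand{\calH}{\mathcal H}
\newcommand{\calL}{\mathcal L}
\newcommand{\calO}{\mathcal O}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\bbC}{\mathbb C}
\newcommand{\one}{\mathbf 1}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
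\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}

\begin{document}

\title{Log-characteristic cycles without cleanliness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a vector bundle with a flat connection on the complement of a simple normal crossings divisor $D$ in a smooth variety $X$. Xiao computed the log-characteristic cycle of $M$ when $M$ is clean. We compute it for every $M$, in every dimension. The answer is the characteristic cycle of a constructible function on the normal torus bundles of the strata of $D$, obtained by integrating the refined irregularities of the restrictions of $M$ to arcs. We deduce a numerical condition that is necessary and sufficient for Xiao's formula to hold. The proof rests on a direct image formula for log-characteristic cycles. This holds for all holonomic modules, and it extends Ginzburg's description of these cycles to irregular modules.
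\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a smooth complex variety of dimension $n$, let $D=\bigcup D_i$ be a divisor with simple normal crossings, and let $j:U=X-D\to X$ be the inclusion. Let $M$ be a vector bundle of rank $d$ on $U$ with an integrable connection. All coherent $\calD_X^{\log}$-submodules of $j_*M$ extending $M$ have the same characteristic cycle in the logarithmic cotangent bundle $\TX$. This is the \emph{log-characteristic cycle} $\ZCar(j_*M)$. On a curve it is $d$ times the zero section $[X]$ plus the fibers over the points of $D$, each counted with the irregularity of $M$ at that point.

In higher dimensions the cycle was computed by Kato \cite{kato} in rank one and by Xiao \cite{xiao} in any rank, in both cases under a \emph{cleanliness} condition. The main theorem of \cite{xiao} says that a clean $M$ satisfies
\begin{equation}\label{E:xiao}
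\ZCar(j_*M)=\ZCar'(M),
\end{equation}
where $\ZCar'(M)$ is built from the refined irregularities at the generic points of $D$. For general $M$, Xiao shows that the difference of the two sides is effective and lies over a subset of codimension at least two, but he does not determine it. It is already nonzero for $e^{(x+y)/xy}$. Blowing up makes $M$ clean \cite{kedlaya2,mochizuki}, but it also changes the cycle and the bundle in which the cycle lives.

Two other lines of work are close to this question. For a \emph{regular} holonomic $\calD_U$-module, Ginzburg \cite[Theorem A1.2]{ginzburg2} proved that the log-characteristic cycle is the closure of the usual one; see \cite{wu1,wu2,wu-zhou} for other proofs and extensions, all for regular modules. For irregular modules, the \emph{non-logarithmic} cycle was computed by Hu and Teyssier \cite{hu-teyssier} on surfaces, and by Kudomi and Takeuchi \cite{kudomi-takeuchi} for several standard classes of modules. That cycle carries less information: it does not see the refined irregularities, even in the clean case.

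\vspace{5pt}
This paper removes the cleanliness hypothesis. Precise statements are in Subsection~\ref{S:statement}; they amount to the following.

(1) \emph{A formula for every $M$.} Over the open stratum of $\bigcap_{i\in I}D_i$, let $X_I^\natural$ be the product of the punctured normal bundles of the $D_i$, $i\in I$. The characteristic cycle of a constructible function $\psi$ on $X^\natural_I$ projects to a cycle $\CCl(\psi)$ of $\TX$. An arc $\gamma$ having contact orders $a=(a_i)$ with the $D_i$ has an initial point in some $X_I^\natural$. Count the exponential factors of $\gamma^*M$ with leading term $t^{-m}$, and integrate this number, with respect to the Euler characteristic, over the arcs with a given initial point. This gives a function $\psi_{a,m}$. For $m$ sufficiently divisible we prove
\[
\ZCar(j_*M)=d\,[X]+(-1)^{n-1}\sum_{a\neq0}\CCl(\psi_{a,m}),
\]
where almost all terms vanish. No resolution enters this statement. We also give a finite version of the formula on any resolution of the turning points.

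(2) \emph{The exact hypothesis for \eqref{E:xiao}.} The equality holds if and only if, at every point of $D$, the Euler characteristic of the irregularity complex takes a value prescribed by the generic refined irregularities. This condition is strictly weaker than cleanliness. On a surface, the deviation from that value gives the multiplicity of the fiber in $\ZCar(j_*M)$.

(3) \emph{Holonomic modules.} Log-characteristic cycles of arbitrary holonomic modules commute with proper direct images. This yields Ginzburg's formula with an explicit correction term for irregular modules.

\vspace{5pt}
The strategy is to compute on a resolution and push forward. Three difficulties arise.

(a) The bundle $\TX$ is not symplectic, so it is not clear that a push-forward exists on the level of cycles. We isolate a class of cones for which it does.

(b) The direct image of a lattice may have torsion along $D$, and a torsion $\calD_X^{\log}$-module may have an $n$-dimensional characteristic variety. The $K$-theoretic formula of Laumon \cite{laumon}, extended to logarithmic modules by Wu and Zhou \cite{wu-zhou}, is therefore not enough. We show that the torsion satisfies a linear relation between residues, which lowers its dimension.

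(c) The push-forward involves excess intersections. We evaluate them by showing that $\CCl$ commutes with integration along fibers.

The passage from a resolution to arcs follows the treatment by Denef and Loeser \cite{DL2} of A'Campo's formula, with the separating resolutions of \cite{BFLN}. The union of the $X^\natural_I$ is the $\bbC^\times$-analogue of the Kato--Nakayama space; compare \cite{CFP}.

\subsubsection*{Structure of the paper}
Section 1 constructs the push-forward and the map $\CCl$. Section 2 treats connections with good formal structure and proves the direct image formula. Section 3 states and proves the main theorem and its consequences.

\subsection*{Notation and convention}
We work over $\bbC$. This loses nothing in characteristic zero, since the data descend to a finitely generated field and $\ZCar$ commutes with extension of scalars.

A \emph{smooth pair} is a smooth variety with a simple normal crossings divisor; disconnected ones are treated componentwise. The letters $(X,D)$ and $(Y,B)$ denote smooth pairs, with $n=\dim X$, $U=X-D$ and $V=Y-B$. A \emph{morphism of pairs} is a morphism $f:Y\to X$ with $f(V)\subseteq U$. For a set $I$ of components of $D$ we put $D_I=\bigcap_{i\in I}D_i$ and $D_I^\circ=D_I-\bigcup_{i\notin I}D_i$. For a component $E$ of $B$, the open stratum $E^\circ$ is defined in the same way. Local coordinates are always adapted to the divisor.

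For a constructible function $\psi$ and any morphism $g$, put $g_!\psi(x)=\int_{g^{-1}(x)}\psi\,d\chi$. On a smooth variety, $\CC$ is the isomorphism from constructible functions to conic Lagrangian cycles that sends the local Euler obstruction $\Eu_W$ to $(-1)^{\dim W}[T^*_W]$. Here $T_W^*$ is the conormal variety. The map $\CC$ commutes with proper push-forward \cite{ginzburg1}, \cite[Chapter IX]{KS}.

\section{Cycles in the logarithmic cotangent bundle}

\subsection{Log-isotropic cones}

\begin{definition}
A \emph{log-map} $(Y,B)\to(X,D)$ is a proper morphism $g:Y\to X$ together with an $\calO_Y$-linear map $dg:g^*\Omega^1_X(\log D)\to\Omega^1_Y(\log B)$ such that
\begin{itemize}
\item $dg(d\varphi)=d(g^*\varphi)$ for every local function $\varphi$;
\item for a local equation $x_i$ of $D_i$, the form $dg(dx_i/x_i)$ is locally $dv/v$, where $v$ is a unit times a Laurent monomial in the local equations of $B$.
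\end{itemize}
Proper morphisms of pairs are log-maps, and log-maps can be composed. We allow $g(Y)\subseteq D$. A log-map gives a correspondence
\[
\TY\xleftarrow{\ dg\ }Y\times_X\TX\xrightarrow{\ \pr\ }\TX .
\]
For a closed conic subset $C\subseteq\TY$ we put $g_\circ C=\pr(dg^{-1}(C))$, which is closed and conic.
\end{definition}

\begin{definition}
Write a covector over $D_I^\circ$ as $\sum_{i\in I}s_i\,dx_i/x_i+\sum_{k\notin I}\xi_k\,dx_k$. The residues $s_i=\res_{D_i}$ do not depend on the coordinates. Fixing $s\in\bbC^I$ defines a smooth variety $T_{I,s}$ of dimension $2(n-|I|)$, with the symplectic form $\omega_{I,s}=\sum_{k\notin I}d\xi_k\wedge dx_k$. (The computation in the next proof, for $g=\mathrm{id}$, shows that this form is intrinsic.)

A closed conic subset $C\subseteq\TX$ is \emph{log-isotropic} if, for all $I$ and $s$, the form $\omega_{I,s}$ vanishes on every smooth locally closed subvariety of $C\cap T_{I,s}$. Then $\dim(C\cap T_{I,s})\le n-|I|$, and so $\dim C\le n$. The zero section is log-isotropic.
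\end{definition}

\begin{lemma}\label{L:isotropic}
Let $g:(Y,B)\to(X,D)$ be a log-map and let $C\subseteq \TY$ be log-isotropic.

(i) The set $g_\circ C$ is log-isotropic.

(ii) Suppose that $g$ is a morphism of pairs and that $C$ lies over a component $E$ of $B$ with $g(E)\subseteq D$. If $\res_E$ vanishes on $C$, then $\dim g_\circ C<n$.
\end{lemma}

\begin{proof}
(i) An irreducible subvariety of $g_\circ C\cap T_{I,s}$ is dominated by a smooth irreducible $W\subseteq dg^{-1}(C)$ lying over one stratum $B_J^\circ$. Locally write $dg(dx_i/x_i)=\sum_{l\in J}a_{il}\,dy_l/y_l+du_i/u_i$ with $u_i$ a unit. Then $dg$ maps $W$ into $C\cap T_{J,s'}$, where $s'_l=\sum_is_ia_{il}$. If $\eta_l$ are the fiber coordinates on $\TY$, then on $W$ we have
\[
\sum_{l\notin J}\eta_l\,dy_l=\sum_{i\in I}s_i\frac{du_i}{u_i}+\sum_{k\notin I}\xi_k\,dx_k .
\]
The $s_i$ are constant on $W$, so differentiating gives $dg^*\omega_{J,s'}=\pr^*\omega_{I,s}$ on $W$. The left side vanishes. The claim follows by generic smoothness.

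(ii) Over $D_I^\circ$, the points of $g_\circ C$ satisfy $\sum_{i\in I}\ord_E(g^*D_i)\,s_i=0$. This relation is nontrivial if $g(E)$ meets $D_I^\circ$, because some $D_i$ contains $g(E)$. By (i), the part of $g_\circ C$ over $D_I^\circ$ has dimension at most $(|I|-1)+(n-|I|)$.
\end{proof}

\subsubsection{Push-forward}
Let $\Lag(X,D)$ be the group of $n$-cycles of $\TX$ with log-isotropic support. For a log-map $g$ and $\alpha\in\Lag(Y,B)$ with support $C$, put
\[
g_\star\alpha=\pr_*\,dg^!\alpha\in A_n(g_\circ C),
\]
where $dg^!$ is the refined Gysin map of a morphism between smooth varieties. Since $\dim g_\circ C\le n$, this class is a well-defined cycle in $\Lag(X,D)$. Its formation is local on $X$. Refined Gysin maps are functorial and commute with proper push-forward \cite[Chapter 6]{fulton}, so $(gg')_\star=g_\star g'_\star$. For empty boundaries, $g_\star$ is the usual push-forward of Lagrangian cycles.

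\begin{lemma}\label{L:zero-section}
(i) For a proper morphism of pairs $f:(Y,B)\to(X,D)$, the cycle $f_\star[Y]$ is the closure in $\TX$ of the cycle $(-1)^{\dim Y}\CC(f_!\one_V)$ of $T^*U$.

(ii) Let $\iota:(X,D)\to(X,\emptyset)$ be the identity of $X$. If $\alpha\in\Lag(X,D)$ is effective, then $\iota_\star\alpha$ is effective, and the supports of $\alpha$ and $\iota_\star\alpha$ have the same image in $X$.
\end{lemma}

\begin{proof}
(i) The set $f^{-1}(D)$ is a union of components of $B$. By Lemma~\ref{L:isotropic}(ii), $f_\star[Y]$ has no component over $D$. So we may assume $D=\emptyset$ and factor $f$ through $\iota:(Y,B)\to(Y,\emptyset)$. Locally, the inverse image of the zero section under $d\iota$ is the reduced complete intersection given by $y_l\eta_l=0$ for the boundary coordinates and $\eta_l=0$ for the others. Hence $\iota_\star[Y]=\sum_J[T^*_{B_J}]=(-1)^{\dim Y}\CC(\one_V)$. Now use that $\CC$ commutes with proper push-forward.

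(ii) Let $C$ be a component of $\alpha$. The set $d\iota^{-1}(C)$ has dimension at most $n$ by Lemma~\ref{L:isotropic}(i). It is cut out locally by $n$ equations in the $2n$-dimensional variety $T^*X\times_XC$. The intersection is therefore proper, and all its components have positive multiplicity. Both $C$ and $d\iota^{-1}(C)$ contain the zero covector over each point of the image of $C$ in $X$.
\end{proof}

\subsection{Constructible functions on normal torus bundles}

\subsubsection{The space $X^\natural$}
Let $X_I^\natural\to D_I^\circ$ be the fiber product of the punctured normal bundles of the $D_i$, $i\in I$. It is smooth of dimension $n$, and local equations $x_i$ give fiber coordinates $p_i$. Put $X^\natural=\coprod_IX_I^\natural$, which includes $X_\emptyset^\natural=U$, and let $\pi:X^\natural\to X$ be the projection.

A morphism of pairs $f$ induces $f^\natural:Y^\natural\to X^\natural$. If $f^*x_i=u_i\prod_{l\in J}y_l^{a_{il}}$ near a point $y\in B_J^\circ$, and $f(y)\in D_I^\circ$, then
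\[
f^\natural\bigl(y,(p_l)_{l\in J}\bigr)=\Bigl(f(y),\bigl(u_i(y)\textstyle\prod_lp_l^{a_{il}}\bigr)_{i\in I}\Bigr).
\]
An arc $\gamma:\Spec\,\bbC[[t]]\to X$ with generic point in $U$ has an \emph{initial point} $\ini(\gamma)\in X^\natural$. It consists of $\gamma(0)$ and the leading coefficients $p_i$ of the series $\gamma^*x_i$. We have $\ini(f\gamma)=f^\natural(\ini(\gamma))$.

\begin{construction}
Let $\overline X{}_I^\natural\to D_I$ be the fiber product of the projective completions of the same normal bundles. With the boundary $\overline X{}_I^\natural-X_I^\natural$, it is a smooth pair. The projection $\pi_I:\overline X{}^\natural_I\to X$ becomes a log-map if we send $dx_i/x_i$ to $dp_i/p_i$ for $i\in I$ and pull back the other basic forms. This is independent of the coordinates, and $d\pi_I$ is an isomorphism. Thus $\pi_{I\star}$ is the ordinary push-forward along a proper map
\[
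q_I:T^*(\overline X{}_I^\natural)^{\log}=\overline X{}_I^\natural\times_X\TX\longrightarrow\TX .
\]
For a constructible function $\psi$ on $X^\natural$ we define
\[
\CCl(\psi)=\sum_Iq_{I*}\,\overline{\CC(\psi|_{X_I^\natural})}.
\]
Each component of the $I$-th term has its generic point over $D_I^\circ$.
\end{construction}

\begin{prop}\label{P:natural}
The map $\CCl$ takes values in $\Lag(X,D)$. For every proper morphism of pairs $f:(Y,B)\to(X,D)$ and every constructible function $\psi$ on $Y^\natural$,
\[
f_\star\CCl(\psi)=\CCl(f^\natural_!\psi).
\]
\end{prop}

\begin{proof}
We may take $\psi=\one_H$, with $H\subseteq Y_J^\natural$ smooth, irreducible and locally closed. Let $f^\natural(Y_J^\natural)\subseteq X_I^\natural$. Take the closure of the graph of $f^\natural|_H$ in $\overline Y{}^\natural_J\times_X\overline X{}^\natural_I$ and resolve it. This gives a smooth pair $(\overline H,\overline H-H)$ with proper morphisms of pairs $\kappa:\overline H\to\overline Y{}_J^\natural$ and $\nu:\overline H\to\overline X{}_I^\natural$. By Lemma~\ref{L:zero-section}(i),
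\[
\CCl(\one_H)=(-1)^{\dim H}\pi_{J\star}\kappa_\star[\overline H],\qquad
\CCl(f^\natural_!\one_H)=(-1)^{\dim H}\pi_{I\star}\nu_\star[\overline H].
\]
The first equality shows that $\CCl$ takes log-isotropic values. By the formula for $f^\natural$, the log-maps $f\pi_J\kappa$ and $\pi_I\nu$ agree over $H$, including their action on forms. Hence they agree everywhere, and the result follows.
\end{proof}

\section{Log-characteristic cycles and direct images}

\subsection{Lattices}
A \emph{lattice} of a holonomic $\calD_U$-module $M$ is a coherent $\calD_X^{\log}$-submodule $\calL\subseteq j_*M$ with $\calL|_U=M$. We use two facts from \cite{xiao}.

First, $\dim\Car(\calL)\le n$; this is Xiao's log-holonomicity theorem. Second, $\Car(\calL)$ and the characteristic cycle of $\calL$ do not depend on $\calL$, because any lattice lies between $\calL(-cD)$ and $\calL(cD)$ for some $c$, and twisting does not change the cycle. We denote them by $\Car(j_*M)$ and $\ZCar(j_*M)$, and we write $j$ for the inclusion of the open part of any pair. The second fact also holds over formal neighborhoods, and the cycle commutes with completion and with extracting roots of the boundary coordinates \cite{xiao}.

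\begin{lemma}\label{L:pure}
For $M\ne0$, the variety $\Car(j_*M)$ has pure dimension $n$. The cycle $\ZCar(j_*M)$ is additive in short exact sequences.
\end{lemma}

\begin{proof}
A nonzero submodule of a lattice has nonzero restriction to $U$. By Bernstein's inequality on $U$, its characteristic variety has dimension exactly $n$. The Gabber--Kashiwara theorem \cite[Appendix IV]{bjork} says that, over a filtered ring with regular commutative graded ring, a finitely generated module whose nonzero submodules all have the same dimension has an equidimensional characteristic variety. This proves the first claim. The second follows, since a lattice induces lattices of submodules and quotients.
\end{proof}

\subsection{Connections with good formal structure}
In this subsection $N$ is a vector bundle with an integrable connection on $V=Y-B$.

\begin{definition}\label{D:sheet}
Let $E$ be a component of $B$, with equation $y$ at its generic point, and let $p$ be the corresponding fiber coordinate on $Y_E^\natural$. For a rational number $r>0$, let $u_1y^{-r},\dots,u_ky^{-r}$ be the leading terms of the exponential factors of slope $r$ in the Levelt--Turrittin decomposition of $N$ along $E$, repeated with multiplicity. The $u_\nu$ are algebraic over $\bbC(E)$, and the forms $d(u_\nu y^{-r})$ are the refined irregularities of slope $r$. By Galois invariance,
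\[
P_{E,r}=\prod_{\nu=1}^k(1-u_\nu p^{-r})\in\bbC(E)[p^{-1}].
\]
This rational function on $Y_E^\natural$ does not depend on $y$.

A \emph{sheet} of $N$ over $E$ is an irreducible component $H\subset Y_E^\natural$ of the zero divisor of some $P_{E,r}$ that dominates $E$. It comes with its \emph{slope} $r_H=r$ and its \emph{multiplicity} $\mu_H$ in that divisor. The sum $\sum_H\mu_H\deg(H/E)$ over all sheets over $E$ is the irregularity $\irr_E(N)$, that is, the sum of all slopes.
\end{definition}

\subsubsection{Good formal structures}\label{SS:good}
Let $e\in Y$ be a closed point near which $B=\{y_1\cdots y_l=0\}$. Put $R=\widehat\calO_{Y,e}[y_1^{1/h},\dots,y_l^{1/h}]$. Let $\theta_k=y_k\partial_k$ for $k\le l$ and $\theta_k=\partial_k$ for $k>l$. We call $N$ \emph{good} if for every $e$ there are an integer $h$ and a decomposition
\begin{equation}\label{E:good}
R\otimes j_*N\simeq\bigoplus_\alpha e^{\phi_\alpha}\otimes P_\alpha[(y_1\cdots y_l)^{-1}]
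\end{equation}
with the following properties. Each $P_\alpha$ is a free $R$-module, of rank $d_\alpha$, with an integrable logarithmic connection. Each $\phi_\alpha$ is $0$ or has the form $u_\alpha y^{-r_\alpha}$, with $u_\alpha\in R^\times$ and $0\ne r_\alpha\in\frac1h\mathbb N^l$. Each $\phi_\alpha-\phi_\beta$ lies in $R$ or has that same form. (For the existence of free lattices $P_\alpha$ in regular modules, see \cite[Theorem 4.1.4]{kedlaya1}.) Goodness is stable under pullback by morphisms of pairs.

The theorem of Kedlaya \cite{kedlaya2} and Mochizuki \cite{mochizuki} states that, for any $N$, there is a proper morphism of pairs $(Y',B')\to(Y,B)$ which induces an isomorphism $Y'-B'\simeq V$ and on which $N$ is good. We call it a \emph{resolution} of $N$.

The next proposition recasts the local computation of Kato and Xiao in terms of sheets. For an arc $\gamma$ with generic point in $V$ and an integer $m\ge1$, let $\mu_m(\gamma^*N)$ be the number of exponential factors of $\gamma^*N$ with leading term $t^{-m}$, counted with multiplicity.

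\begin{prop}\label{P:good}
Suppose that $N$ is good.

(i) Every sheet over $E$ is finite \'etale over $E^\circ$.

(ii) If $\gamma(0)\in E^\circ$ and $\gamma$ has contact order $c$ with $E$, then
\[
\mu_m(\gamma^*N)=\sum_{H\text{ over }E,\ cr_H=m}\mu_H\one_H(\ini(\gamma)).
\]

(iii) We have $\ZCar(j_*N)=(-1)^{\dim Y}\CCl(\varphi_N)$, where
\[
\varphi_N=\mathrm{rank}(N)\one_V-\sum_H\mu_H\one_H
\]
and $H$ runs over all sheets. Every component of this cycle dominates $Y$ or a component of $B$.
\end{prop}

\begin{proof}
Let $e\in E^\circ$, so that $l=1$, and let $\bar u_\alpha\in\widehat\calO_{E,e}^\times$ be the reduction of $u_\alpha$. Levelt--Turrittin decompositions are compatible with extension of the residue field. Hence $P_{E,r}=\prod_{r_\alpha=r}(1-\bar u_\alpha p^{-r})^{d_\alpha}$. After base change to $\widehat\calO_{E,e}$ and extraction of an $h$-th root of $p$, we obtain
\begin{equation}\label{E:sheets}
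\sum_{r_H=r}\mu_HH=\sum_{r_\alpha=r}d_\alpha\,\{p^r=\bar u_\alpha\}.
\end{equation}
Each divisor on the right is finite \'etale over the base. By the condition on $\phi_\alpha-\phi_\beta$, any two of them are equal or disjoint. This proves (i).

The exponential factors of $\gamma^*N$ are the $\gamma^*\phi_\alpha$, with multiplicities $d_\alpha$. If $\ini(\gamma)=(e,p)$, the nonzero ones have leading terms $\bar u_\alpha(e)p^{-r_\alpha}t^{-cr_\alpha}$. So \eqref{E:sheets} also proves (ii).

For (iii), let $e$ be arbitrary. If $\phi_\alpha=0$, then $\calL_\alpha=P_\alpha$ is a lattice of the $\alpha$-th summand of \eqref{E:good}, and its cycle is $d_\alpha$ times the zero section. Otherwise write $\theta_k\phi_\alpha=v_ky^{-r_\alpha}$, and note that $v_k$ is a unit when $r_{\alpha,k}>0$. Fix such a $k$. Then $\calL_\alpha=\bigcup_{c\ge0}y^{-cr_\alpha}P_\alpha$ is a lattice, the displayed filtration is good, and
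\[
\gr\,\calL_\alpha\simeq\bigl(R[\eta]/(y^{r_\alpha}\eta_k,\ v_k\eta_i-v_i\eta_k\ \text{for all }i)\bigr)^{d_\alpha}.
\]
Its cycle is $d_\alpha$ times the sum of the zero section and the restriction to the divisor $\{y^{r_\alpha}=0\}$ of the line bundle spanned by $y^{r_\alpha}d\phi_\alpha$. In particular the fibers of $\Car(j_*N)$ over $Y$ have dimension at most one. This gives the last assertion.

It remains to compare multiplicities near a point $e\in E^\circ$. Since $y=(y^{1/h})^h$, the part of $\ZCar(j_*N)$ lying over $E$ becomes $\sum_\alpha d_\alpha r_\alpha[L_\alpha]$ over $\widehat\calO_{E,e}$. Here $L_\alpha$ is the line spanned by $d\bar u_\alpha/\bar u_\alpha-r_\alpha\,dy/y$. The conormal bundle of $\{p^{r_\alpha}=\bar u_\alpha\}$ is spanned by $d\bar u_\alpha/\bar u_\alpha-r_\alpha\,dp/p$. On the degree $h$ cover used in \eqref{E:sheets}, it therefore maps onto $L_\alpha$ with degree $hr_\alpha$. Dividing by $h$, we find that $\sum_H\mu_Hq_{E*}[T^*_H]$ also becomes $\sum_\alpha d_\alpha r_\alpha[L_\alpha]$. Since $\CC(\one_H)=(-1)^{\dim Y-1}[T_H^*]$, this proves (iii).
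\end{proof}

Let $\calQ$ be a $\calD_Y^{\log}$-module killed by the ideal of a component $E=\{y=0\}$ of $B$. Then $y\partial_y$ acts on $\calQ$ as a globally defined $\calD_Y^{\log}$-linear endomorphism $\Res_E$.

\begin{lemma}\label{L:b-function}
Let $N$ be good and let $\calL$ be any lattice. For each $E$ there is a nonzero $b_E\in\bbC[s]$ with $b_E(\Res_E)=0$ on $\calL/\calL(-E)$.
\end{lemma}

\begin{proof}
By coherence and quasi-compactness, it suffices to find such a polynomial for each stalk. By faithful flatness we may pass to $R$. We keep the name $\calL$, and we write $y=y_1$ for the equation of $E$ and $\theta=\theta_1$. After multiplying the $P_\alpha$ by a monomial, we may assume $\calL\subseteq\calL_0=\bigoplus\calL_\alpha$, with $\calL_\alpha$ as in the previous proof.

If $\phi_\alpha$ has a pole along $E$, then $\calL_\alpha=y^{1/h}\calL_\alpha$. Otherwise $\theta\phi_\alpha$ maps $\calL_\alpha$ into $y^{1/h}\calL_\alpha$, so $\theta$ acts on $\calL_\alpha/y^{1/h}\calL_\alpha$ through the residue of $P_\alpha$. This residue is horizontal, so its characteristic polynomial has constant coefficients. Thus $b_0(\theta)\calL_0\subseteq y^{1/h}\calL_0$ for some nonzero $b_0\in\bbC[s]$. Since $\theta y^c=y^c(\theta+c)$, for every $k$ a product $b$ of translates of $b_0$ satisfies $b(\theta)\calL_0\subseteq y^k\calL_0$.

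We finish with an Artin--Rees argument (compare \cite{wu2}). The submodules $\calL_0\cap y^{-k}\calL$ of the noetherian module $\calL_0$ increase with $k$, so they stabilize. Hence $\calL\cap y^k\calL_0\subseteq y\calL$ for large $k$. For such $k$ we get $b(\theta)\calL\subseteq y\calL$.
\end{proof}

\subsection{Direct images}
Let $f:(Y,B)\to(X,D)$ be a proper morphism of pairs, and let $f_+$ denote the usual direct image of $\calD$-modules along $V\to U$. For a quasi-coherent $\calD_Y^{\log}$-module $\calL$ put
\begin{equation}\label{E:direct-image}
f^{\log}_+\calL=Rf_*\Bigl(\Omega_Y^\bullet(\log B)\otimes_{\calO_Y}\calL\otimes_{\calO_Y}f^*\calD_X^{\log}\Bigr)[\dim Y].
\end{equation}
The complex in parentheses is the logarithmic de Rham complex of $\calL\otimes f^*\calD_X^{\log}$. We convert the resulting right $\calD_X^{\log}$-modules into left ones using $\omega_X(D)$. The functor commutes with filtered direct limits, and $\calH^kf_+^{\log}(j_*N)=j_*\calH^kf_+N$.

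Write $[\calL]_k$ for the $k$-dimensional part of the characteristic cycle of a coherent module $\calL$. The following lemma is the formula of \cite{laumon,wu-zhou}, with attention to supports.

\begin{lemma}\label{L:laumon}
Let $\calL$ be coherent, with log-isotropic characteristic variety $C$. Then the modules $\calH^kf_+^{\log}\calL$ are coherent, their characteristic varieties lie in $f_\circ C$, and
\[
\sum_k(-1)^k[\calH^kf^{\log}_+\calL]_n=f_\star[\calL]_{\dim Y}.
\]
\end{lemma}

\begin{proof}
We may assume $X$ affine. Choose a good filtration of $\calL$. Filter the complex in \eqref{E:direct-image} by the tensor product filtration, shifted by the degree of forms. View the graded complex on $\TY\times_X\TX$. Up to a line bundle, it is the pullback of $\gr\,\calL$ tensored with the Koszul complex of the section $(\eta,\xi)\mapsto\eta+df(\xi)$ of the pullback of $\Omega^1_Y(\log B)$. The sign of $\xi$ is irrelevant because all sets and cycles are conic. The cohomology of this complex is coherent and supported on $df^{-1}(C)$, which is proper over $\TX$.

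Hence the first page of the spectral sequence of the filtration is finitely generated over $\gr\,\calD_X^{\log}$ and supported on $f_\circ C$. The filtration is exhaustive and bounded below, and the first page is noetherian. So the spectral sequence stabilizes at a finite page, which is the graded module of good filtrations on the $\calH^kf_+^{\log}\calL$. This proves the first two claims. It also shows that $\sum(-1)^k\gr\,\calH^kf_+^{\log}\calL$ and the alternating sum of the first page have the same class in the Grothendieck group of coherent sheaves supported on $f_\circ C$.

Apply the Riemann--Roch transformation $\tau$ of \cite[Theorem 18.3 and Example 18.3.12]{fulton}. It commutes with proper push-forward, and it sends a sheaf to its cycle plus terms of lower dimension. It turns tensoring with the Koszul complex of a section into the localized top Chern class of that section, up to terms of lower dimension. Here that class computes $df^!$. Taking the terms of dimension $n$ in $A_*(f_\circ C)_{\mathbb Q}$ gives the formula, since $A_n(f_\circ C)$ is the free group of $n$-cycles.
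\end{proof}

\subsubsection{Stratifications}\label{SS:devissage}
Let $M$ be a holonomic $\calD_U$-module. There is a stratification of $U$ by smooth irreducible subvarieties $i_W:W\to U$ for which all the modules $M_W^k=\calH^k(Li_W^*M)$ are vector bundles \cite[Theorem 3.3.1]{HTT}. The localization triangles give
\begin{equation}\label{E:devissage}
[M]=\sum_{W,k}(-1)^{k+n-\dim W}[i_{W+}M_W^k]
\end{equation}
in the Grothendieck group of holonomic modules. By compactification, resolution of singularities and \ref{SS:good}, each $i_W$ extends to a proper morphism of pairs $f_W:(Y_W,B_W)\to(X,D)$ with $Y_W-B_W=W$, such that all the $M_W^k$ are good.

\begin{theorem}\label{T:direct-image}
Let $f:(Y,B)\to(X,D)$ be a proper morphism of pairs and let $N$ be any holonomic $\calD_V$-module. Then $\ZCar(j_*N)\in\Lag(Y,B)$, and
\[
\sum_k(-1)^k\ZCar(j_*\calH^kf_+N)=f_\star\ZCar(j_*N).
\]
\end{theorem}

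\begin{proof}
Suppose first that $N$ is a good connection. Then $\Car(j_*N)$ is log-isotropic by Propositions~\ref{P:good}(iii) and \ref{P:natural}.

Let $\calL$ be a lattice. We pass from $\calL(cB)$ to $\calL((c+1)B)$ by adding one component $E$ at a time. Each successive quotient $\calQ$ is a twist of $\calL/\calL(-E)$, and it is killed by $b_E(\Res_E+c+1)$. After replacing $\calL$ by $\calL(c_0B)$ with $c_0$ large, we may assume that $\Res_E$ is bijective on all these quotients for $c\ge0$. There are two cases.

\emph{Case $f(E)\not\subseteq D$.} Let $y$ be a local equation of $E$. Since $\ord_E(f^*D_i)=0$ for all $i$, the image of $y\partial_y$ in $f^*T_X(-\log D)$ is divisible by $y$. So $y\partial_y$ acts on $\calQ\otimes f^*\calD_X^{\log}$ as $\Res_E\otimes1$, which is bijective. The de Rham complex is locally the Koszul complex of commuting operators, one of which is $y\partial_y$. It is therefore acyclic, as in \cite{deligne}, and $f_+^{\log}\calQ=0$.

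\emph{Case $f(E)\subseteq D$.} The set $\Car(\calQ)$ is contained in $\Car(j_*N)$ and lies over $E$. The function $\res_E$ vanishes on it, because a nonzero polynomial in $y\partial_y$ kills $\calQ$. By Lemmas~\ref{L:laumon} and \ref{L:isotropic}(ii), the cohomology modules of $f_+^{\log}\calQ$ are supported on $D$ and have characteristic varieties of dimension less than $n$.

Consequently, for each $c\geq0$, the kernel and cokernel of $\calH^kf_+^{\log}\calL\to\calH^kf_+^{\log}\calL(cB)$ are supported on $D$ and have characteristic varieties of dimension less than $n$. In the limit over $c$ we get a map
\[
\calH^kf_+^{\log}\calL\longrightarrow j_*\calH^kf_+N .
\]
It is an isomorphism over $U$, so its image is a lattice. By noetherianity, its kernel equals the kernel at some finite level $c$. Therefore $[\calH^kf_+^{\log}\calL]_n=\ZCar(j_*\calH^kf_+N)$. Lemma~\ref{L:laumon} now gives the theorem for $N$.

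In general, both sides are additive by Lemma~\ref{L:pure}. By \ref{SS:devissage}, we may replace $N$ by the class of $g_+N'$, where $g$ is a proper morphism of pairs with target $(Y,B)$ and $N'$ is good. The cycle of this class is $g_\star\ZCar(j_*N')$, which lies in $\Lag(Y,B)$. The good case for $fg$ and the identity $(fg)_\star=f_\star g_\star$ finish the proof.
\end{proof}

\begin{remark}\label{R:special}
For $\iota:(X,D)\to(X,\emptyset)$, the theorem says that $\iota_\star\ZCar(j_*M)$ is the usual characteristic cycle of the $\calD_X$-module $j_*M$. For $X$ proper and the map to a point, it gives $\chi_{\mathrm{dR}}(M)=(-1)^n\deg([X]\cdot\ZCar(j_*M))$.
\end{remark}

\section{Main theorem}

\subsection{Statement of the main theorem}\label{S:statement}
Until Theorem~\ref{T:holonomic}, $M$ is a vector bundle of rank $d$ on $U$ with an integrable connection. Nothing is assumed about its singularities along $D$.

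\begin{definition}
Let $a=(a_i)$ be a nonzero family of nonnegative integers indexed by the components of $D$, and let $I=\{i:a_i>0\}$. Let $\Cont^a$ be the set of arcs of $X$ having contact order $a_i$ with $D_i$ for every $i$. For $m\ge1$ and $p\in X_I^\natural$, put
\[
\psi_{a,m}(p)=\int_{\gamma\in\Cont^a,\ \ini(\gamma)=p}\mu_m(\gamma^*M)\,d\chi .
\]
We show below that the integrand comes from a constructible function on jets of some finite order. The integral is taken on such a jet space. The order does not matter, since truncation maps are affine bundles. In the language of \cite{xiao}, the integrand is the multiplicity of $-mt^{-m}\,dt/t$ among the refined irregularities of $\gamma^*M$.
\end{definition}

\begin{theorem}\label{T:main}
(i) Each $\psi_{a,m}$ is a well-defined constructible function. If $m$ is sufficiently divisible, then $\CCl(\psi_{a,m})=0$ for all but finitely many $a$, and
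\[
\ZCar(j_*M)=d\,[X]+(-1)^{n-1}\sum_{a\ne0}\CCl(\psi_{a,m}).
\]

(ii) Let $f:(Y,B)\to(X,D)$ be any resolution of $M$. Put $\psi_f=\sum_H\mu_Hf^\natural_!\one_H$, where $H$ runs over the sheets of $M$ on $(Y,B)$. Then
\[
\ZCar(j_*M)=d\,[X]+(-1)^{n-1}\CCl(\psi_f).
\]
In (i) one may take any $m$ such that all the $m/r_H$ are integers.
\end{theorem}

\subsubsection{Comparison with the generic refined irregularities}
By \cite{xiao}, the cycle $\ZCar'(M)$ is the part of $\ZCar(j_*M)$ whose components dominate $X$ or a component of $D$. We introduce two integers at each point $z\in D$.

The first is the local irregularity
\[
\irr_z(M)=\sum_k(-1)^{k+1}\dim\mathcal Ext^k_{\calD_X^{\mathrm{an}}}\bigl((j_*M)^{\mathrm{an}},\calO_X^{\mathrm{an}}\bigr)_z .
\]
The second depends only on the refined irregularities at the generic points of $D$. Put $\psi'=\sum_H\mu_H\Eu_H$, where $H$ now runs over the sheets of $M$ on $(X,D)$ itself. These hypersurfaces may be singular and need not be finite over $D$. Define
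\[
\irr'_z(M)=\int_{\pi^{-1}(z)}\psi'\,d\chi .
\]
In particular $\irr'_z(M)=0$ at the singular points of $D$.

\begin{theorem}\label{T:criterion}
(i) For every resolution $f$ and every $z\in D$,
\[
\irr_z(M)=\sum_E\irr_E(M)\,\chi\bigl(E^\circ\cap f^{-1}(z)\bigr),
\]
where $E$ runs over the components of $B$.

(ii) We have $\ZCar(j_*M)-\ZCar'(M)=(-1)^{n-1}\CCl(\psi_f-\psi')$. The support of this cycle projects onto the closure of $\{z\in D:\irr_z(M)\ne\irr'_z(M)\}$. In particular,
\[
\ZCar(j_*M)=\ZCar'(M)\iff\irr_z(M)=\irr'_z(M)\ \text{for all }z\in D.
\]
\end{theorem}

Part (i) is a formula of A'Campo type; compare \cite{hu-teyssier,kudomi-takeuchi}. We include it to make the criterion computable. Let $F_z$ denote the fiber of $\TX$ over $z$.

\begin{corollary}\label{C:fibers}
(i) If $n$ components of $D$ meet at $z$, then the multiplicity of $F_z$ in $\ZCar(j_*M)$ is $(-1)^{n-1}\irr_z(M)$.

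(ii) If $n=2$, then $\ZCar(j_*M)=\ZCar'(M)+\sum_{z\in D}m_z[F_z]$, where
\[
m_z=\sum_H\mu_H\sum_{p\in H\cap\pi^{-1}(z)}\mathrm{mult}_p(H)\;-\;\irr_z(M)
\]
and $H$ runs over the sheets of $M$ on $(X,D)$.
\end{corollary}

\begin{theorem}\label{T:holonomic}
Let $M$ be any holonomic $\calD_U$-module, with characteristic cycle $\CC(M)$ in $T^*U$.

(i) In the notation of \ref{SS:devissage},
\[
\ZCar(j_*M)=\overline{\CC(M)}+(-1)^{n-1}\sum_{W,k}(-1)^k\sum_H\mu_H\,\CCl\bigl((f_W^\natural)_!\one_H\bigr),
\]
where $H$ runs over the sheets of $M_W^k$ over those components $E$ of $B_W$ with $f_W(E)\subseteq D$.

(ii) The difference $\ZCar(j_*M)-\overline{\CC(M)}$ depends only on the integers $\sum_k(-1)^k\mu_m(\calH^kL\gamma^*M)$, for $m\ge1$ and arcs $\gamma$ with $\gamma(0)\in D$ and generic point in $U$.

(iii) Every component of $\Car(j_*M)$ has the form $q_I(\overline{T_Z^*})$ for an irreducible algebraic subvariety $Z$ of some $X_I^\natural$.
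\end{theorem}

A regular module has no sheets, and (i) is then Ginzburg's theorem. For modules that are not vector bundles, the formula in (i) uses a stratification and compactifications of the strata. We do not claim a resolution-free integral formula in that generality.

\subsection{Computation on a resolution}

\subsubsection{Proof of Theorem~\ref{T:main}(ii), apart from the choice of $m$}
The map $f$ induces an isomorphism $V\simeq U$. Write $N$ for $M$ viewed on $(Y,B)$. By Theorem~\ref{T:direct-image} and Propositions~\ref{P:good}(iii) and \ref{P:natural},
\[
\ZCar(j_*M)=f_\star\ZCar(j_*N)=(-1)^n\CCl(f_!^\natural\varphi_N)=(-1)^n\CCl(d\,\one_U-\psi_f).
\]
It remains to note that $(-1)^n\CCl(\one_U)=[X]$.\qed

\subsubsection{Proof of Theorem~\ref{T:holonomic}}
The same three results, applied to \eqref{E:devissage}, give
\[
\ZCar(j_*M)=(-1)^n\CCl(\varphi),\qquad\varphi=\sum_{W,k}(-1)^k(f_W^\natural)_!\varphi_{M_W^k}.
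\]
Restriction to $T^*U$ shows that $\CC(M)=(-1)^n\CC(\varphi|_U)$. The part of $\varphi$ lying over $D$ comes exactly from the sheets over components $E$ with $f_W(E)\subseteq D$. This proves (i). Part (iii) follows from the definition of $\CCl$ and Lemma~\ref{L:pure}.

For (ii), choose the stratification and the $f_W$ for two modules simultaneously. Fix $E$ with $f_W(E)\subseteq D$, a slope $r$, and an integer $c\geq1$ such that $m=cr$ is an integer. Every point of $(Y_W)_E^\natural$ is the initial point of an arc with contact order $c$ along $E$. By Proposition~\ref{P:good}(ii), the integers in the statement determine the function $\sum_k(-1)^k\sum_{r_H=r}\mu_H\one_H$ on $(Y_W)^\natural_E$. Now apply (i).\qed

\subsection{Passage to arcs}
We prove Theorem~\ref{T:main}(i). Fix a resolution $f:(Y,B)\to(X,D)$; note that $B=f^{-1}(D)$. For a prime divisor $E$ lying over $D$ on a birational model of $X$, put $w_E=(\ord_ED_i)_i\neq0$. Write $|\cdot|$ for the sum of the entries. Fix $a$ and $m$.

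\subsubsection{Separating the components}
There is a composite $g:(Y',B')\to(Y,B)$ of blowups of double intersections of boundary components such that $|w_E|+|w_{E'}|>|a|$ whenever two distinct components $E,E'$ of $B'$ meet. Indeed, blow up an intersection $E\cap E'$ for which this sum is minimal. This separates $E$ from $E'$, and all new intersecting pairs have a larger sum. After finitely many steps the minimum increases, and we repeat. The map $f'=fg$ is again a resolution of $M$.

Every arc in $\Cont^a$ lifts uniquely to $Y'$. Its contact orders $c_E$ with the components of $B'$ satisfy $\sum c_Ew_E=a$, so exactly one of them is nonzero. Hence $f'$ induces a bijection
\[
\coprod_{(E,c):\ cw_E=a}\Cont^{cE}\longrightarrow\Cont^a,
\]
where $\Cont^{cE}$ consists of the arcs centered on $E^\circ$ with contact order $c$. The union is finite.

\subsubsection{Change of variables}
The relative canonical divisor $K_{Y'/X}$ is supported on $B'$. It therefore has a constant contact order $\kappa=\kappa(E,c)$ along $\Cont^{cE}$. We use the following result of Denef and Loeser \cite[Lemma 3.4]{DL1}; see also \cite[\S1]{ELM}. Let $l\ge2\kappa$, and take an $l$-jet of $Y'$ with contact order $\kappa$ along $K_{Y'/X}$. Then the fiber through it of the map induced by $f'$ on $l$-jets is an affine space, and all jets in this fiber agree modulo $t^{l-\kappa+1}$.

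Choose $l\geq |a|$ with $l\ge2\kappa$ and $l\ge\kappa+c$ for all the pairs $(E,c)$ above. On $l$-jets, the bijection above becomes a surjection whose fibers are affine spaces. On each fiber, the pair $(E,c)$ and the initial point in $Y'^\natural_E$ are constant. By Proposition~\ref{P:good}(ii), $\mu_m(\gamma^*M)$ therefore descends to a constructible function on the $l$-jets of $\Cont^a$. Thus $\psi_{a,m}$ is well defined and constructible, and it can be computed on $Y'$. The $l$-jets of $\Cont^{cE}$ with a given initial point also form an affine space. We conclude that
\begin{equation}\label{E:arcs}
\psi_{a,m}=\sum_{(E,c):\ cw_E=a}\ \ \sum_{H\text{ over }E,\ cr_H=m}\mu_H\,f'^\natural_!\one_H .
\end{equation}

\subsubsection{The new divisors do not contribute}
Since $g$ is a composite of blowups of strata, $dg$ is an isomorphism. So $g_\star$ is an ordinary push-forward of cycles and preserves effectivity. By Theorem~\ref{T:direct-image}, it sends the log-characteristic cycle of $M$ on $Y'$ to the one on $Y$.

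By Proposition~\ref{P:good}(iii), the former is $d[Y']$ plus the sum of the effective cycles $(-1)^{n-1}\mu_H\CCl(\one_H)$, and the latter has no component over a subset of codimension two. Hence $g_\star\CCl(\one_H)=0$ for every sheet $H$ over a $g$-exceptional divisor. By Proposition~\ref{P:natural}, such a sheet has $\CCl(f'^\natural_!\one_H)=0$.

The other sheets are those of $M$ on $Y$, because $g$ is an isomorphism over the smooth locus of $B$. Suppose that $m/r_H$ is an integer for each of them. Then \eqref{E:arcs} gives
\[
\CCl(\psi_{a,m})=\sum_{H:\ (m/r_H)w_{E(H)}=a}\mu_H\,\CCl(f^\natural_!\one_H),
\]
where $H$ runs over the sheets on $Y$ and $E(H)$ is the divisor below $H$. Each of these finitely many sheets occurs for exactly one $a$. Summing over $a$ gives $\CCl(\psi_f)$. This completes the proof of Theorem~\ref{T:main}.\qed

\subsection{The criterion and examples}

\subsubsection{Proof of Theorem~\ref{T:criterion}}
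For $\iota:(X,D)\to(X,\emptyset)$ we have $\iota^\natural=\pi$. So Proposition~\ref{P:natural} gives
\begin{equation}\label{E:iota}
\iota_\star\CCl(\psi)=\CC(\pi_!\psi)
\end{equation}
for every constructible function $\psi$ on $X^\natural$.

By Remark~\ref{R:special} and Theorem~\ref{T:main}(ii), the usual characteristic cycle of $j_*M$ is $(-1)^n\CC(d\,\one_U-\pi_!\psi_f)$. Kashiwara's local index theorem \cite{kashiwara} says that it also equals $(-1)^n\CC(\sigma)$, where $\sigma$ is the stalkwise Euler characteristic of the solution complex. Hence $\pi_!\psi_f(z)=\irr_z(M)$ for $z\in D$. The sheets over $E$ are finite \'etale over $E^\circ$, of total degree $\irr_E(M)$ when counted with multiplicity. This gives (i).

A resolution is an isomorphism outside a subset of $X$ of codimension at least two. So $M$ is good outside such a subset, and there Proposition~\ref{P:good}(iii) identifies $\ZCar(j_*M)$ with $d[X]+(-1)^{n-1}\CCl(\psi')$. Every component of $\CCl(\psi')$ dominates a component of $D$, because $\CC(\Eu_H)=\pm[T_H^*]$ and $H$ does so. Therefore
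\[
\ZCar'(M)=d\,[X]+(-1)^{n-1}\CCl(\psi'),
\]
and the formula in (ii) follows.

Let $\Delta=\ZCar(j_*M)-\ZCar'(M)$. Let $\epsilon$ be the function $z\mapsto\irr_z(M)-\irr'_z(M)$ on $D$, extended by zero to $X$. By \eqref{E:iota},
\begin{equation}\label{E:defect}
\iota_\star\Delta=(-1)^{n-1}\CC(\epsilon).
\end{equation}
The support of $\CC(\epsilon)$ projects onto the closure of $\{\epsilon\ne0\}$. Since $\Delta$ is effective, Lemma~\ref{L:zero-section}(ii) shows that the support of $\Delta$ has the same projection.\qed

\subsubsection{Proof of Corollary~\ref{C:fibers}}
We have $\iota_\star[F_z]=[T_z^*X]=\CC(\one_z)$.

In (i), the point $z$ is a connected component of a stratum. Only the restriction of $\psi_f$ to $\pi^{-1}(z)$ can contribute to the multiplicity of $F_z$, and $\CCl$ of this restriction is a multiple of $[F_z]$. By \eqref{E:iota}, the multiple is $\pi_!\psi_f(z)=\irr_z(M)$.

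In (ii), $\Delta$ is a combination $\sum m_z[F_z]$ of fibers, and \eqref{E:defect} gives $m_z=-\epsilon(z)$. The Euler obstruction of a curve at a point is its multiplicity there.\qed

\begin{example}
Let $D=\{xy=0\}\subset\mathbb A^2$ and $M=e^\phi$, where $\phi=(x+y)/(xy)^b$ and $b\ge1$. Blowing up the origin gives a divisor $E_1$ of irregularity $2b-1$. The only remaining turning point is where $E_1$ meets the strict transform of $x+y=0$. There $\phi=v/u^{2b-1}$ in suitable coordinates, and $2b-1$ further blowups resolve it.

On this resolution, $E_1^\circ$ is a projective line minus three points. The later divisors have open part $\bbC^\times$, except for the last, along which $\phi$ has no pole. Thus $\irr_0(M)=-(2b-1)$, and
\[
\ZCar(j_*M)=\ZCar'(M)+(2b-1)[F_0].
\]
\end{example}

\begin{example}
Let $X=\mathbb A^1\times\mathbb A^{n-1}$, $D=\{x=0\}$ and $M=e^{g(y)/x^b}$, where $g$ is any nonzero polynomial and $b\geq1$. The refined irregularity is $x^{-b}(dg-bg\,dx/x)$. So $M$ is not clean at any point of $D$ where $g$ and $dg$ both vanish.

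Take $m$ sufficiently divisible. If $ab<m$, then $\psi_{a,m}=0$. If $ab=m$, then $\psi_{a,m}=\one_H$ with $H=\{p^b=g(y)\}$. If $ab>m$, the condition on the arc is $g(y(t))=p^bt^{ab-m}+\cdots$. Rescaling $t$ in $y(t)$ shows that $\psi_{a,m}$ is then independent of $p$. Each component of its characteristic cycle is thus stable under $\bbC^\times$ and is contracted by the projection to $\TX$, so $\CCl(\psi_{a,m})=0$. Theorem~\ref{T:main}(i) gives
\[
\ZCar(j_*M)=[X]+(-1)^{n-1}\CCl(\one_H)=\ZCar'(M),
\]
however singular $g$ is. The condition of Theorem~\ref{T:criterion} follows from cleanliness by Xiao's theorem, and this example shows that it is strictly weaker.
\end{example}

\begin{thebibliography}{99}

\bibitem{bjork} J.-E. Bj\"ork, \emph{Analytic $\calD$-modules and applications}, Kluwer, 1993.

\bibitem{BFLN} N. Budur, J. Fern\'andez de Bobadilla, Q. T. L\^e and H. D. Nguyen, Cohomology of contact loci, arXiv:1911.08213.

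\bibitem{CFP} J.-B. Campesato, G. Fichou and A. Parusi\'nski, Motivic, logarithmic, and topological Milnor fibrations, preprint, 2021.

\bibitem{deligne} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{DL1} J. Denef and F. Loeser, Germs of arcs on singular algebraic varieties and motivic integration, \emph{Invent. Math.} 135 (1999), 201--232.

\bibitem{DL2} J. Denef and F. Loeser, Lefschetz numbers of iterates of the monodromy and truncated arcs, \emph{Topology} 41 (2002), 1031--1040.

\bibitem{ELM} L. Ein, R. Lazarsfeld and M. Musta\c t\u a, Contact loci in arc spaces, \emph{Compos. Math.} 140 (2004), 1229--1244.

\bibitem{fulton} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{ginzburg1} V. Ginzburg, Characteristic varieties and vanishing cycles, \emph{Invent. Math.} 84 (1986), 327--402.

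\bibitem{ginzburg2} V. Ginzburg, Admissible modules on a symmetric space, \emph{Ast\'erisque} 173--174 (1989), 199--255.

\bibitem{HTT} R. Hotta, K. Takeuchi and T. Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Birkh\"auser, 2008.

\bibitem{hu-teyssier} H. Hu and J.-B. Teyssier, Cohomological boundedness for flat bundles on surfaces and applications, arXiv:2204.14230.

\bibitem{kashiwara} M. Kashiwara, \emph{Systems of microdifferential equations}, Birkh\"auser, 1983.

\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{kato} K. Kato, Class field theory, $\calD$-modules, and ramification on higher dimensional schemes, Part I, \emph{Amer. J. Math.} 116 (1994), 757--784.

\bibitem{kedlaya1} K. S. Kedlaya, Good formal structures for flat meromorphic connections, I: surfaces, \emph{Duke Math. J.} 154 (2010), 343--418.

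\bibitem{kedlaya2} K. S. Kedlaya, Good formal structures for flat meromorphic connections, II: excellent schemes, \emph{J. Amer. Math. Soc.} 24 (2011), 183--229.

\bibitem{kudomi-takeuchi} K. Kudomi and K. Takeuchi, On characteristic cycles of irregular holonomic $D$-modules, arXiv:2503.10090.

\bibitem{laumon} G. Laumon, Sur la cat\'egorie d\'eriv\'ee des $\calD$-modules filtr\'es, in \emph{Algebraic geometry (Tokyo/Kyoto, 1982)}, Lecture Notes in Math. 1016, Springer, 1983, 151--237.

\bibitem{mochizuki} T. Mochizuki, Wild harmonic bundles and wild pure twistor $D$-modules, \emph{Ast\'erisque} 340 (2011).

\bibitem{wu1} L. Wu, Characteristic cycles associated to holonomic $\calD$-modules, arXiv:2011.14527.

\bibitem{wu2} L. Wu, with an appendix by C. Sabbah, Generalized nearby cycles via relative and logarithmic $\calD$-modules, arXiv:2602.05314.

\bibitem{wu-zhou} L. Wu and P. Zhou, Log $\calD$-modules and index theorems, arXiv:1904.09276.

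\bibitem{xiao} L. Xiao, Cleanliness and log-characteristic cycles for vector bundles with flat connections, \emph{Math. Ann.} 362 (2015), 469--522; arXiv:1104.1224.

\end{thebibliography}

\end{document}
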